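# Diffusive limit of random walks on scale-free tessellations in every dimension via entropy dissipation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider reversible random walks on random tessellations of $\mathbb R^d$ that are translation invariant only modulo scaling. Under first-moment conditions, we prove a quenched invariance principle and the $L^1$-convergence of the transition densities for every $d\ge2$. This extends the planar theorem of Gwynne, Miller and Sheffield to higher dimensions, a problem recorded by Bou-Rabee and Gwynne. The proof replaces planarity by the energy-dissipation inequality for the forward Kolmogorov equation.

## 1. Introduction

Most invariance principles for walks in random environments assume that the environment is stationary. The environment seen from the particle is then a stationary process, to which the ergodic theorem applies [14]. Many tessellations in random geometry are not stationary: their cells have no typical size, and a distant region resembles a neighborhood of the origin only after a random dilation. Gwynne, Miller and Sheffield [10] proved a quenched invariance principle for such *scale-free* environments in the plane. Their theorem is a basic tool for embeddings of random planar maps; see [11] for a recent application.

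The case $d\ge3$ has remained open. The expected setting is one in which conductances are multiplied by $\Lambda^{d-2}$ when space is dilated by $\Lambda$; see [10, Section 1.5]. Bou-Rabee and Gwynne [8, Section 1.5] list the extension as an open problem. They identify the main obstacle as the passage from $L^2$ to $L^\infty$ bounds for harmonic functions, which in [10] depends on planarity. Their own results hold in all dimensions, but concern orthogonal tilings with special conductances, for which the walk is a martingale. For stationary conductances on $\mathbb Z^d$, first moments suffice when $d=2$ [6], while the theorems of [2, 5] for $d\ge3$ require higher moments; see the survey [1].

Our setting is a random tessellation $\mathcal T$ with conductances $\vartheta(K,L)$ between adjacent cells. The walk $X$ jumps from $K$ to $L$ at rate $\kappa(K,L)=\vartheta(K,L)/|K|$. When it starts from a cell $o$, its density $p_t(K)=\mathrm P_o(X_t=K)/|K|$ solves

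$$\partial_tp_t=Qp_t,\qquad Qf(K)=\sum_{L\sim K}\kappa(K,L)\,[f(L)-f(K)].\tag{fK}$$

We answer two questions.

(a) Do the hypotheses of [10], adapted to dimension $d$, imply convergence to a non-degenerate Brownian motion?

(b) Does the convergence hold for the densities, and is it uniform in the starting cell, as it is in the plane?

The answer to (a) is yes. For (b), the densities converge in $L^1$, but uniformity can fail for every $d\ge3$.

### Outline of strategy

We take our main idea from Hraivoronska and Tse [12], who treat (fK) as a generalized gradient flow of the entropy. They show that the dissipated entropy controls both the *flux* and the *spatial variation* of the solution [12, Lemmas 4.4 and 4.7]. Thus compactness needs no pointwise regularity theory. They identify the limit under a *zero-local-average* condition on the cell centers.

Their estimates assume uniformly regular cells, uniformly bounded rescaled rates, and bounded rescaled initial entropy. None of these is available here. We proceed in three steps.

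1. *Averages along the walk.* We prove an ergodic theorem along the walk, although no stationary environment process is available. It replaces the uniform bounds of [12]. The proof adapts Garsia's proof of Hopf's maximal lemma [9].
2. *Compactness.* The variation estimate forces the entropy to decrease at the diffusive rate. The flux estimate, in a pathwise form based on the forward-backward decomposition of Lyons and Zheng [15], prevents it from decreasing faster. This interplay of entropy and displacement goes back to Nash [16]; see [3, 17] for its use in random environments.
3. *Identification.* We move the cell centers so that the zero-local-average condition holds. This is a version of the classical corrector construction [6, 14]. The flux estimate shows that the correction is negligible along the path, so no $L^\infty$ bound on it is needed.

### Outline of the paper

Section 2 contains the assumptions, the main result and examples. Sections 3, 4 and 5 carry out the three steps. Theorem A is proved in Section 6.

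## 2. Assumptions and Main Results

### 2.1. Tessellations

Let $d\ge2$. A *weighted tessellation* $\mathcal T$ consists of:

- a locally finite family of compact sets with non-empty interior, called *cells*, which cover $\mathbb R^d$ and have pairwise intersections of measure zero;
- a symmetric adjacency relation $K\sim L$, which can hold only for distinct cells that intersect;
- conductances $\vartheta(K,L)=\vartheta(L,K)\in(0,\infty)$ for $K\sim L$.

We write $|K|$, $h_K$ and $x_K$ for the volume, diameter and barycenter of $K$, and $K_y$ for the cell containing $y$ when it is unique. Functions of cells are identified with piecewise constant functions on $\mathbb R^d$. Set

$$\pi(K)=\sum_{L\sim K}\vartheta(K,L),\qquad \pi^*(K)=\sum_{L\sim K}\frac1{\vartheta(K,L)},\qquad \nabla f(K,L)=f(L)-f(K).$$

The symbol $\sum_e$ denotes a sum over unoriented edges $e=\{K,L\}$. Note that $|x_K-x_L|\le h_K+h_L$ for $K\sim L$.

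> **Connectedness along lines (Con).** For every segment parallel to a coordinate axis, the cells meeting it induce a connected subgraph.

In particular, the whole graph is connected and locally finite.

### 2.2. Invariance and moment assumptions

For $\Lambda>0$ and $z\in\mathbb R^d$, the tessellation $\Lambda(\mathcal T-z)$ has cells $\Lambda(K-z)$ and conductances $\Lambda^{d-2}\vartheta$. We call these maps *similarities*. A measurable function of a tessellation and some marked points or cells has *degree* $\alpha$ if it is multiplied by $\Lambda^\alpha$ when the similarity is applied to all its arguments.

Let $\mathcal T$ be random, with law $\mathbb P$.

> **Translation invariance modulo scaling (MT).** Every $F(\mathcal T,x,y)\ge0$ of degree $-d$ satisfies
> $$\mathbb E\int F(\mathcal T,0,y)\,dy=\mathbb E\int F(\mathcal T,y,0)\,dy.$$

Under (MT) the origin almost surely lies in only one cell. Indeed, if $N$ is the null set of points in several cells, apply (MT) to $F=\mathbb 1_N(x)\sum_{K\ni x}\mathbb 1_K(y)/|K|$.

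> **Moments (Mom).**
> $$\mathbb E\Big[\frac{h_{K_0}^2\,\pi(K_0)}{|K_0|}\Big]<\infty,\qquad \mathbb E\Big[\frac{h_{K_0}^{2d-2}\,\pi^*(K_0)}{|K_0|}\Big]<\infty.$$

The exponents are those that make both quantities scale invariant. For $d=2$, these three assumptions are those of [10], with translation invariance in its mass-transport form.

Let $\mathcal I$ be the $\sigma$-field of events invariant under all similarities. The law is *ergodic modulo scaling* if $\mathcal I$ is trivial. An *integrable field* is a function $\nu(\mathcal T,K)$ of degree $0$ with $\mathbb E|\nu(K_0)|<\infty$. We write $\langle\nu\rangle=\mathbb E[\nu(K_0)\mid\mathcal I]$. Given $\mathcal T$, the law and expectation of the walk started at $K$ are $\mathrm P_K$ and $\mathrm E_K$.

### 2.3. Main result

**Theorem A.** *Let $d\ge2$ and assume (Con) almost surely, (MT) and (Mom). There is an $\mathcal I$-measurable, symmetric, almost surely positive definite matrix $\mathbb T$ such that, for almost every $\mathcal T$ and every starting cell $o$, the walk does not explode and the following hold as $R\to\infty$.*

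1. *Under $\mathrm P_o$, the process $\big(R^{-1}x_{X_{R^2t}}\big)_{t\ge0}$ converges in law, in the Skorokhod space, to a Brownian motion from $0$ with covariance $t\mathbb T$.*
2. *If $\gamma_t$ is the centered Gaussian density with covariance $t\mathbb T$, then*
$$\int_{\mathbb R^d}\big|R^dp_{R^2}(Ry)-\gamma_1(y)\big|\,dy\to0 .$$

*If the law is ergodic modulo scaling, then $\mathbb T$ is deterministic.*

**Remark 2.1.** The jump chain of $X$ is the discrete-time walk with transition probabilities $\vartheta(K,L)/\pi(K)$. By Lemma 3.2, the cells visited up to time $R^2t$ have diameter $o(R)$ in probability. So the linearly interpolated discrete-time walk converges to Brownian motion modulo time parametrization, for any choice of points in the cells. This is the form of convergence in the main theorem of [10].

### 2.4. Examples

**Example 2.2 (Stationary conductances).** Take the unit cubes of a uniformly shifted copy of $\mathbb Z^d$, with stationary nearest-neighbor conductances. Then (Con) and (MT) hold, and (Mom) says that $\vartheta$ and $1/\vartheta$ are integrable. Already in this case, moments of order less than one do not suffice [4].

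**Example 2.3 (A cascade).** Take a system of nested dyadic grids whose law is invariant under translations and dilations. Its side lengths are $2^{U+k}$, $k\in\mathbb Z$, with $U$ uniform on $[0,1]$, and each grid is uniformly positioned. Give the cubes $S$ independent labels $\xi_S$, uniform on $[1-\varepsilon,1+\varepsilon]$ with $\varepsilon\le\frac12$. The rule
$$W(S)=W(\text{parent of }S)+\xi_S$$
defines $W$ up to an additive constant, which we distribute according to Lebesgue measure.

The cells are the closed cubes with $0<W(S)\le\xi_S$. Intersecting cells are adjacent, with conductance $(h_Kh_L)^{(d-2)/2}$, so (Con) holds. This defines a $\sigma$-finite measure $\mathbb M$, invariant under similarities. The event $\{1\le h_{K_0}<2\}$ has mass $\mathbb E\xi_S=1$. Let $\mathbb P$ be the restriction of $\mathbb M$ to it.

For $F$ of degree $-d$, the measure $F(\mathcal T,0,y)\,\mathbb M(d\mathcal T)\,dy$ is dilation invariant. The sets $\{1\le h_{K_0}<2\}$ and $\{1\le h_{K_y}<2\}$ are both fundamental domains for dilation by powers of $2$, so they have equal mass. Translating the second by $-y$ gives (MT).

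Let $J$ be the least $j$ such that $K_0$ lies in the interior of its $j$-th ancestor. Then $\mathbb P(J>j)\le2d\,2^{-j}$. Every neighbor of $K_0$ descends from the $J$-th ancestor, at a depth $J'$ with $|J'-J|\le C(1+\varepsilon J)$. Both quantities in (Mom) are therefore at most $C2^{C\varepsilon J}$, with $C=C(d)$. Hence Theorem A applies for small $\varepsilon$. Here the logarithm of the cell size at distance $R$ has fluctuations of order $\sqrt{\log R}$.

**Example 2.4 (No uniformity for $d\ge3$).** In the plane, the convergence modulo time parametrization is uniform over starting cells within distance $O(R)$ of the origin [10, Theorem 3.10]. The following example, related to those of [7], shows that this fails for $d\ge3$.

We work in the setting of Example 2.2. For $\ell=2^k$, $k\ge1$, choose $z_k$ uniformly in $\{0,\dots,2\ell-1\}^d$, independently in $k$. The *wires* of level $k$ are the sets $z+\{0,\dots,\ell\}e_1$ with $z\in z_k+2\ell\mathbb Z^d$. Edges inside a wire get conductance $\ell^{5/4}$, and the other edges touching it get $\ell^{-5/4}$. The highest level takes priority, and untouched edges get conductance $1$.

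An edge is touched by level $k$ with probability $O(\ell^{1-d})$. So the field is well defined and stationary, and (Mom) holds because $d-1>5/4$.

The wire starting at $z_k$ is affected by a higher level with probability $O(\ell^{2-d})$. Almost surely it is intact for all large $k$. From its midpoint, the jump chain reaches an endpoint in $O(\ell^2)$ steps on average, and leaves the wire with probability $O(\ell^{-5/2})$ per step. With probability tending to one, it travels a distance $\ell/2$ along a straight line.

## 3. Ergodic theory without stationarity

### 3.1. Consequences of mass transport

**Lemma 3.1.** *If $f(\mathcal T,K,L)\ge0$ has degree $d$, then*
$$\mathbb E\Big[\frac1{|K_0|}\sum_Lf(K_0,L)\Big]=\mathbb E\Big[\frac1{|K_0|}\sum_Lf(L,K_0)\Big].\tag{3.1}$$
*A similarity-invariant property that holds almost surely for $K_0$ holds almost surely for all cells.*

*Proof.* Apply (MT) to $f(K_x,K_y)/(|K_x||K_y|)$. For the second claim, take $f(K,L)=|K|\,\mathbb 1\{K\text{ fails the property}\}$. ∎

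By (3.1) and (Mom), the following are integrable fields:
$$a(K)=1+\sum_{L\sim K}\kappa(K,L)(h_K+h_L)^2,\qquad b(K)=\frac{h_K^{2d-2}\pi^*(K)}{|K|}.$$
Since $\pi\pi^*\ge1$, we have $2h_K^d\le h_K^2\pi(K)+h_K^{2d-2}\pi^*(K)$. Thus $h_K^d/|K|$ is integrable too.

**Lemma 3.2 (Growth).** *Almost surely, for every $\varepsilon>0$ there is $C_\varepsilon$ such that*
$$h_K\le\varepsilon|x_K|+C_\varepsilon\quad\text{for all cells }K.\tag{3.2}$$
*Moreover, almost surely $\int_{B_R}a=O(R^{d+1})$ as $R\to\infty$.*

*Proof.* The kernel
$$k(y,x)=\frac1{|K_x|}\Big(\frac{h_{K_x}}{h_{K_x}+|x-y|}\Big)^{d+1}$$
has degree $-d$. Put $Z(y)=\int k(y,x)\,dx$. By (MT), $\mathbb EZ(0)=C\,\mathbb E[h_{K_0}^d/|K_0|]<\infty$. Since
$$Z(0)\ge\sum_K\Big(\frac{h_K}{2h_K+|x_K|}\Big)^{d+1},$$
only finitely many cells have $h_K>\varepsilon|x_K|$. This proves (3.2).

By Fatou's lemma, $G_M=\{Z\le M\}$ is closed. Suppose it is non-empty, and let $y^*$ be a point of $G_M$ nearest to $y$. For $x\in G_M$ we have $|x-y^*|\le2|x-y|$, and therefore
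$$\int_{G_M}k(y,x)\,dx\le2^{d+1}Z(y^*)\le2^{d+1}M .$$
Applying (MT) to $a(y)k(y,x)\mathbb 1_{G_M}(x)$ gives
$$\mathbb E\Big[\mathbb 1_{\{Z(0)\le M\}}\int a(y)k(y,0)\,dy\Big]\le2^{d+1}M\,\mathbb E\,a(K_0).$$
As $M$ is arbitrary, $\int a(y)(1+|y|)^{-d-1}dy<\infty$ almost surely. ∎

By (3.2), each set $\{K:|x_K|\le r\}$ is finite, and the largest diameter $h(r)$ of a cell meeting $B_r$ is $o(r)$. Also, there is $r_0$ such that
$$r\ge r_0,\quad |x_K|\le2r,\quad L\sim K\quad\Longrightarrow\quad|x_L|\le3r.\tag{3.3}$$

### 3.2. Averages along the walk

A fixed time horizon is not scale invariant, so (MT) cannot be applied directly to the semigroup. We apply it to an optimal stopping problem, which has no time horizon.

**Lemma 3.3.** *Let $f$ be an integrable field with $\langle f\rangle<0$ almost surely. Then almost surely there is $u:\mathcal T\to[0,\infty)$ with $Qu+f\le0$.*

*Proof.* Set $u_0=0$ and
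$$\pi(K)u_{n+1}(K)=\Big(|K|f(K)+\sum_{L\sim K}\vartheta(K,L)u_n(L)\Big)_+ .$$
The functions $u_n$ have degree $2$ and increase with $n$. By (3.1),
$$\mathbb E\frac{\pi u_{n+1}(K_0)}{|K_0|}\le\mathbb E|f(K_0)|+\mathbb E\frac{\pi u_n(K_0)}{|K_0|},$$
so all these expectations are finite.

Since $u_{n-1}\le u_n$, every cell satisfies
$$|K|f(K)\,\mathbb 1_{\{u_n(K)>0\}}\ge\pi(K)u_n(K)-\sum_{L\sim K}\vartheta(K,L)u_n(L).$$
Take $K=K_0$, divide by $|K_0|$, and integrate over an event $A\in\mathcal I$. The right side has integral zero by (3.1). With $u=\lim u_n$, we obtain
$$\mathbb E\big[f(K_0)\,\mathbb 1_A\mathbb 1_{\{u(K_0)>0\}}\big]\ge0.$$

The recursion gives $\pi(K)u(K)\ge|K|f(K)+\sum_L\vartheta(K,L)u(L)$. By connectedness, $u$ is either finite everywhere or infinite everywhere. For $A=\{u\equiv\infty\}\in\mathcal I$ we get $\mathbb E[\langle f\rangle\mathbb 1_A]\ge0$, so $\mathbb P(A)=0$. The last inequality for $u$ is then $Qu+f\le0$. ∎

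Let $\tau_R$ be the first time at which $|x_{X_t}|>R$, and let $\zeta=\lim_R\tau_R$ be the explosion time. For an integrable field $\nu\ge0$, apply Lemma 3.3 to $\nu-\langle\nu\rangle-\varepsilon$. Dynkin's formula at $t\wedge\tau_R$ and monotone convergence give
$$\mathrm E_K\int_0^{t\wedge\zeta}\nu(X_s)\,ds\le u(K)+(\langle\nu\rangle+\varepsilon)\,t\qquad\text{for all }K,\ t.\tag{3.4}$$

**Lemma 3.4.** *Almost surely, for all $o$ and $t$, we have $\mathrm P_o(\tau_R\le t)=O(R^{-3/2})$. In particular, $\zeta=\infty$ and*
$$m(t):=\mathrm E_o\sup_{s\le t}|x_{X_s}|<\infty .$$

*Proof.* Let $\lambda=R^{-3/2}$ and $w(K)=\mathrm E_K\exp\big(-\lambda\int_0^{\tau_R}a(X_s)\,ds\big)$. Then $0\le w\le1$, and $Qw=\lambda aw$ on $\{|x_K|\le R\}$. Put
$$I(r)=\sum_{|x_K|\le r}|K|\,a(K)\,w(K)^2 .$$
For $r_0\le r\le R/3$, let $\eta(K)=\min\{1,(2-|x_K|/r)_+\}$. Summation by parts and (3.3) yield
$$\lambda I(r)\le-\sum_e\vartheta\,\nabla w\,\nabla(\eta^2w)=\sum_e\vartheta\big[w(K)w(L)(\nabla\eta)^2-(\nabla(\eta w))^2\big]\le r^{-2}I(3r).$$
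Iterating $n=2d+8$ times and using Lemma 3.2, we find for large $R$ that
$$I(3^{-n}R)\le CR^{-n/2}I(R)\le CR^{-3}.$$
Hence $w(o)=O(R^{-3/2})$. Finally,
$$\mathrm P_o(\tau_R\le t)\le\mathrm P_o\Big(\lambda\int_0^{t\wedge\zeta}a(X_s)\,ds>1\Big)+e\,w(o),$$
and the first term is $O(\lambda)$ by (3.4). ∎

**Proposition 3.5 (Ergodic theorem).** *Let $\nu$ be an integrable field. Almost surely, for every $o$,*
$$\frac1t\int_0^t\nu(X_s)\,ds\to\langle\nu\rangle\quad\text{in }L^1(\mathrm P_o).$$

*Proof.* By (3.4), applied to $|\nu|\mathbb 1_{\{|\nu|>n\}}$, it suffices to treat bounded $\nu$. Let $f=\nu-\langle\nu\rangle$, with $|f|\le M$. Lemma 3.3 provides $u_\pm\ge0$ with $Qu_\pm\pm f\le\varepsilon$. By Dynkin's formula and Fatou's lemma,
$$\mathrm E_Ku_\pm(X_t)\pm\mathrm E_K\int_0^tf(X_s)\,ds\le u_\pm(K)+\varepsilon t .$$
For $u=u_++u_-$, it follows that
$$\Big|\mathrm E_K\int_0^tf(X_s)\,ds\Big|\le u(K)+\varepsilon t,\qquad \mathrm E_Ku(X_t)\le u(K)+2\varepsilon t .$$
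The Markov property now gives
$$\mathrm E_o\Big(\int_0^tf(X_s)\,ds\Big)^2=2\int_0^t\mathrm E_o\Big[f(X_s)\,\mathrm E_{X_s}\!\int_0^{t-s}f(X_r)\,dr\Big]ds\le2Mt\,\big(u(o)+2\varepsilon t\big).$$
Divide by $t^2$, let $t\to\infty$, and then let $\varepsilon\to0$ along a sequence. ∎

## 4. Energy dissipation and compactness

We will apply Section 3 to countably many fields. Fix $\mathcal T$ outside the corresponding null sets, and fix $o$. From now on, constants may depend on $\mathcal T$ and $o$, and $\mathrm E=\mathrm E_o$.

### 4.1. The energy-dissipation inequality

The entropy and the Fisher information are
$$\mathcal E_t=\int p_t\log p_t\,dy,\qquad\mathcal D_t=\sum_e\vartheta\,(\nabla\sqrt{p_t})^2 .$$
Reversibility gives $p_t\le1/|o|$. By (3.2) and Lemma 3.4,
$$\int|y|\,p_t(y)\,dy\le C(1+m(t))<\infty .$$
Hence $p_t\log p_t$ is integrable. Comparison with a product of Laplace densities gives, for every orthonormal basis $(v_i)$,
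$$-\mathcal E_t\le\sum_{i=1}^d\log\Big(2e\int|y\cdot v_i|\,p_t(y)\,dy\Big)\le C+d\log(1+m(t)).\tag{4.1}$$

**Lemma 4.1.** *For $0\le s\le t$,*
$$\mathcal E_t+4\int_s^t\mathcal D_r\,dr\le\mathcal E_s.\tag{EDI}$$
*Moreover, $\int\varphi(p_t)$ is non-increasing in $t$ for every convex $\varphi\in C^1[0,\infty)$ with $\varphi(0)=\varphi'(0)=0$.*

*Proof.* Let $p^n$ solve (fK) from time $s$ on the finite set $\{|x_K|\le n\}$, with initial value $p_s$ there and value zero outside. Then $p^n\uparrow p$, and
$$\frac d{dt}\int\varphi(p^n)=-\sum_e\vartheta\,\nabla p^n\,\nabla\varphi'(p^n).$$
By Fatou's lemma,
$$\int\varphi(p_t)+\int_s^t\sum_e\vartheta\,\nabla p_r\,\nabla\varphi'(p_r)\,dr\le\int\varphi(p_s).$$
This proves the second claim.

Now choose $\varphi'(z)=\log_+(z/\varepsilon)$ with $\varepsilon\le1$. Then
$$\varphi(z)=z\log z-(1+\log\varepsilon)z+r_\varepsilon(z),$$
where $0\le r_\varepsilon(z)\le z(1+|\log z|)$ and $r_\varepsilon\to0$ pointwise. The linear terms cancel because mass is conserved, and $\int r_\varepsilon(p_s)$ and $\int r_\varepsilon(p_t)$ tend to zero. The summands $\nabla p\,\nabla\varphi'(p)$ increase to $\nabla p\,\nabla\log p\ge4(\nabla\sqrt p)^2$. Letting $\varepsilon\to0$ gives (EDI). ∎

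### 4.2. Variation and flux estimates

Define the variation of a function of cells by
$$V(f)=\sum_e(h_K\wedge h_L)^{d-1}|\nabla f| .$$
Since $|\nabla p|=|\nabla\sqrt p|\,\big(\sqrt{p(K)}+\sqrt{p(L)}\big)$, the Cauchy–Schwarz inequality gives
$$V(p_t)^2\le2\,\mathcal D_t\;\mathrm E\,b(X_t).\tag{4.2}$$

**Lemma 4.2.** *Let $f\ge0$ be an integrable function of cells. Then $\|f\|_{d/(d-1)}\le V(f)$, and for each coordinate vector $e_i$,*
$$\int_{B_r}|f(y+se_i)-f(y)|\,dy\le\big(|s|+h(r+|s|)\big)V(f).\tag{4.3}$$

*Proof.* By (Con), $|f(y+se_i)-f(y)|$ is at most the sum of $|\nabla f|$ over the edges whose two cells both meet the segment $[y,y+se_i]$. The set of $y$ for which this segment meets a cell of diameter $h$ has measure at most $h^{d-1}(h+|s|)$. Integration gives (4.3).

On almost every line parallel to $e_i$, the function $f$ is integrable and so has essential infimum zero. Hence $f\le f_i$ almost everywhere, where $f_i$ is the sum of $|\nabla f|$ over the edges whose two cells both meet that line. The function $f_i$ does not depend on $y_i$, and its integral over the other coordinates is at most $V(f)$. The Loomis–Whitney inequality gives
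$$\int f^{d/(d-1)}\le\int\prod_if_i^{1/(d-1)}\le V(f)^{d/(d-1)}.\qquad∎$$

For an antisymmetric function $\theta$ on oriented edges, put
$$\Gamma\theta(K)=\sum_{L\sim K}\kappa(K,L)\,|\theta(K,L)|^2 .$$
The flux of (fK) is $-\vartheta\nabla p$. As for (4.2), we have
$$\Big(\sum_e\vartheta\,|\nabla p_t|\,|\theta|\Big)^2\le2\,\mathcal D_t\;\mathrm E\,\Gamma\theta(X_t).\tag{4.4}$$
This bound on the mean flux also controls the paths.

**Lemma 4.3 (Pathwise flux estimate).** *Let $\theta$ be real and antisymmetric, and let $0<s<t$. Put*
$$N_r=\sum_{s<q\le r}\theta(X_{q-},X_q),\qquad G=\int_s^t\mathrm E\,\Gamma\theta(X_q)\,dq,$$
*where the sum runs over jump times. Then*
$$\mathrm E\sup_{s\le r\le t}|N_r|\le\big(3+\sqrt{\mathcal E_s-\mathcal E_t}\,\big)\sqrt G .$$

*Proof.* By non-explosion and Fatou's lemma, we may assume that $\theta$ has finite support.

For each cell, $p_q$ is positive and continuous on $[s,t]$. At time $q$, jumps from $L$ to $K$ occur at mean rate $p_q(L)\vartheta(K,L)$. So the time-reversed chain jumps from $K$ to $L$ at rate $\kappa(K,L)p_q(L)/p_q(K)$. Define
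$$\beta(K)=\sum_L\kappa(K,L)\theta(K,L),\qquad\hat\beta_q(K)=\sum_L\kappa(K,L)\frac{p_q(L)}{p_q(K)}\theta(K,L).$$
Both are bounded. The processes
$$M_r=N_r-\int_s^r\beta(X_q)\,dq,\qquad\hat M_r=-(N_t-N_r)-\int_r^t\hat\beta_q(X_q)\,dq$$
are, respectively, a martingale with $M_s=0$ and a martingale in reversed time with $\hat M_t=0$. For the second, we used the antisymmetry of $\theta$.

Both have the same squared jumps, so $\mathrm EM_t^2=\mathrm E\hat M_s^2=G$. Moreover,
$$2N_r=M_r+\hat M_r-\hat M_s+\int_s^r(\beta-\hat\beta_q)(X_q)\,dq .$$
By Doob's inequality, the martingale terms contribute at most $5\sqrt G$ to the expected supremum. By (4.4) and (EDI),
$$\int_s^t\mathrm E|\beta-\hat\beta_q|(X_q)\,dq\le2\int_s^t\sum_e\vartheta\,|\nabla p_q|\,|\theta|\,dq\le\sqrt{2(\mathcal E_s-\mathcal E_t)\,G}.$$
Adding the two bounds proves the claim. ∎

### 4.3. Diffusive bounds

**Theorem 4.4.** *For all $t\ge1$,*
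$$m(t)\le C\sqrt t,\qquad\Big|\mathcal E_t+\frac d2\log t\Big|\le C .$$
*In particular, $\mathcal E_t-\mathcal E_{2t}\le C$.*

*Proof.* By Jensen's inequality, Lemma 4.2 and (4.2),
$$e^{2\mathcal E_t/d}\le\|p_t\|_{d/(d-1)}^2\le2\,\mathcal D_t\;\mathrm E\,b(X_t).$$
The function $Y_t=e^{-2\mathcal E_t/d}$ is non-decreasing. By (EDI), for almost every $t$,
$$Y_t'\ge\frac8d\,Y_t\mathcal D_t\ge\frac4{d\,\mathrm E\,b(X_t)}.$$
The Cauchy–Schwarz inequality and (3.4) give
$$Y_t\ge\frac{4t^2}{d\int_0^t\mathrm E\,b(X_s)\,ds}\ge ct\qquad(t\ge1).$$
Thus
$$\mathcal E_t\le C-\frac d2\log t.\tag{4.5}$$

Let $\alpha(t)=(1+m(t))/\sqrt t$, which is finite by Lemma 3.4. From (4.1) and (4.5),
$$0\le\mathcal E_t-\mathcal E_{2t}\le C+d\log\alpha(2t).$$
Apply Lemma 4.3 on $[t,2t]$ to each coordinate of $\theta(K,L)=x_L-x_K$, for which $\Gamma\theta\le a$. Together with (3.4), this gives
$$\sqrt2\,\alpha(2t)\le\alpha(t)+C\big(1+\sqrt{\mathcal E_t-\mathcal E_{2t}}\,\big)\le\alpha(t)+\tfrac1{10}\alpha(2t)+C'.$$
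Since $\sqrt2-\frac1{10}>1$, the sequence $\alpha(2^k)$ is bounded. Monotonicity of $m$ yields $m(t)\le C\sqrt t$. The lower bound on $\mathcal E_t$ then follows from (4.1). ∎

Together with (3.2), the theorem implies
$$\mathrm E\sup_{s\le t}h_{X_s}=o(\sqrt t).\tag{4.6}$$

## 5. Harmonic coordinates

Let $\mathcal H$ be the Hilbert space of real antisymmetric edge functions $\theta(\mathcal T,K,L)$ of degree $1$, with norm $\|\theta\|^2=\mathbb E\,\Gamma\theta(K_0)$. Let $\mathcal G$ be the space of functions $g(\mathcal T,K)$ of degree $1$ such that $|g(K)|/h_K$ is bounded by a deterministic constant. Since $a$ is integrable, $\nabla\mathcal G\subset\mathcal H$, and the coordinates of $\nabla x=x_L-x_K$ lie in $\mathcal H$.

**Lemma 5.1.** *Almost surely there is $\Phi:\mathcal T\to\mathbb R^d$, with $\nabla\Phi\in\mathcal H^d$, that satisfies the zero-local-average condition*
$$\sum_{L\sim K}\vartheta(K,L)\,(\Phi(L)-\Phi(K))=0\quad\text{for all }K.\tag{5.1}$$
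*Moreover, there are $g_n\in\mathcal G^d$ such that $\psi_n=x-\Phi-g_n$ satisfies $\langle\Gamma\nabla\psi_n\rangle\to0$ almost surely.*

*Proof.* Work with one coordinate at a time. Let $\theta$ be the orthogonal projection of $\nabla x$ onto $(\nabla\mathcal G)^\perp$. For $g\in\mathcal G$, antisymmetry and (3.1) give
$$0=(\theta,\nabla g)_{\mathcal H}=-2\,\mathbb E\Big[g(K_0)\sum_L\kappa(K_0,L)\theta(K_0,L)\Big].$$
The use of (3.1) is justified because $h_K\sum_L\kappa|\theta|\le(a\,\Gamma\theta)^{1/2}$ is integrable. Choose
$$g(K)=h_K\operatorname{sign}\sum_L\kappa(K,L)\theta(K,L).$$
Then $\sum_L\vartheta(K,L)\theta(K,L)=0$ at $K_0$, and hence at every cell by Lemma 3.1.

Next choose $g_n\in\mathcal G$ with $\sum_n\|\nabla x-\theta-\nabla g_n\|^2<\infty$. Almost surely, $\langle\Gamma(\nabla x-\theta-\nabla g_n)\rangle\to0$. By Lemma 3.1, also $\nabla(x-g_n)\to\theta$ on every edge. Thus $\theta$ sums to zero around every cycle, and $\theta=\nabla\Phi$ for some $\Phi$. ∎

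Normalize $\Phi(o)=0$. As in [12], the diffusion tensor is an average of the second moments of the jumps:
$$T(K)=\sum_{L\sim K}\kappa(K,L)\,\nabla\Phi(K,L)\otimes\nabla\Phi(K,L),\qquad\mathbb T=\langle T\rangle.\tag{5.2}$$
The entries of $T$ are integrable fields. By (5.1) and (3.4), $\Phi(X_t)$ is a square-integrable martingale with predictable covariation $\int_0^tT(X_s)\,ds$.

**Proposition 5.2.** *We have $\mathrm E\sup_{s\le t}|x_{X_s}-\Phi(X_s)|=o(\sqrt t)$.*

*Proof.* Apply Lemma 4.3 to the coordinates of $\nabla\psi_n$ on each interval $[2^k,2^{k+1}]$, $k\ge0$. By Theorem 4.4, the entropy drop on each interval is bounded uniformly in $k$. Summing over $2^k\le t$ and using (3.4), we get
$$\limsup_{t\to\infty}\frac1{\sqrt t}\,\mathrm E\sup_{1\le s\le t}|\psi_n(X_s)-\psi_n(X_1)|\le C\,\langle\Gamma\nabla\psi_n\rangle^{1/2},$$
with $C$ independent of $n$.

For fixed $n$, (4.6) gives $\mathrm E\sup_{s\le t}|g_n(X_s)|=o(\sqrt t)$. Also, $\mathrm E\sup_{s\le1}|x_{X_s}-\Phi(X_s)|<\infty$ by Lemma 3.4 and Doob's inequality. Since $x-\Phi=g_n+\psi_n$, the claim follows on letting $n\to\infty$. ∎

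## 6. Convergence result

### 6.1. Convergence of the paths

We use the martingale functional central limit theorem in the following form [13, Theorem VIII.3.22]. Let $M^R$ be square-integrable martingales in $\mathbb R^d$ starting at $0$. Suppose that for all $t,\eta>0$, in probability:

- the predictable covariation of $M^R$ at time $t$ tends to $t\mathbb T$;
- the compensator of $\sum_{s\le t}|\Delta M^R_s|^2\mathbb 1_{\{|\Delta M^R_s|>\eta\}}$ tends to $0$.

Then $M^R$ converges in law to Brownian motion with covariance $t\mathbb T$.

**Proposition 6.1.** *The process $R^{-1}x_{X_{R^2t}}$ converges in law to Brownian motion with covariance $t\mathbb T$, and $\mathbb T$ is positive definite.*

*Proof.* Let $M^R_t=R^{-1}\Phi(X_{R^2t})$. The first condition follows from Proposition 3.5.

For the second, consider the integrable fields
$$\nu_n(K)=\sum_{L\sim K}\kappa(K,L)\,|\nabla\Phi|^2\,\mathbb 1\{|\nabla\Phi|>n(h_K+h_L)\},$$
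for which $\langle\nu_n\rangle\to0$ almost surely. By Theorem 4.4, the event $\{\sup_{s\le R^2t}|x_{X_s}|\le AR\}$ has probability at least $1-C\sqrt t/A$ for large $R$. On this event, for fixed $n$ and large $R$, (3.2) and (3.3) give $n(h_K+h_L)\le\eta R$ for all visited cells $K$ and all $L\sim K$. The compensator is then at most
$$R^{-2}\int_0^{R^2t}\nu_n(X_s)\,ds,$$
whose mean tends to $t\langle\nu_n\rangle$. Letting $n\to\infty$ and $A\to\infty$ verifies the second condition. Proposition 5.2 transfers the convergence from $M^R$ to the walk.

Suppose that $v\cdot\mathbb Tv=0$ for a unit vector $v$. Proposition 3.5 gives $\mathrm E(v\cdot\Phi(X_t))^2=o(t)$. By Proposition 5.2 and (4.6),
$$\int|v\cdot y|\,p_t(y)\,dy=o(\sqrt t).$$
Complete $v$ to an orthonormal basis. The other first moments are $O(\sqrt t)$, so (4.1) gives $\mathcal E_t+\frac d2\log t\to+\infty$. This contradicts Theorem 4.4. ∎

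### 6.2. Strong convergence of the densities

Write $\rho^R_s(y)=R^dp_{R^2s}(Ry)$. By Proposition 6.1 and (4.6), $\rho^R_{s_R}$ converges weakly to $\gamma_s$, as a probability measure, whenever $s_R\to s>0$.

**Proposition 6.2.** *We have $\rho_1^R\to\gamma_1$ in $L^1(\mathbb R^d)$.*

*Proof.* We first prove strong convergence at suitable earlier times. By (4.2), (EDI), Theorem 4.4 and (3.4),
$$\int_{R^2/2}^{R^2}V(p_t)\,dt\le CR .$$
Given $\eta\in(0,\frac12)$, we can therefore choose $s_R\in[1-\eta,1]$ with $V(p_{R^2s_R})\le C/(\eta R)$.

Let $\omega_\delta$ be a smooth probability density supported in $B_\delta$. Apply (4.3) in each coordinate direction and use $h(r)=o(r)$. For every $A$,
$$\limsup_{R\to\infty}\big\|\rho^R_{s_R}-\rho^R_{s_R}*\omega_\delta\big\|_{L^1(B_A)}\le C\delta/\eta .$$
Along any subsequence with $s_R\to s$, weak convergence gives $\rho^R_{s_R}*\omega_\delta\to\gamma_s*\omega_\delta$ in $L^1(B_A)$. Letting $\delta\to0$ shows that $\rho^R_{s_R}\to\gamma_s$ in $L^1_{\rm loc}$. As all these functions are probability densities, the convergence holds in $L^1$.

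To reach time $1$, take the convex, $1$-Lipschitz function $\varphi(z)=z^2/(1+z)$. By Lemma 4.1, $\int\varphi(\rho^R_s)$ is non-increasing in $s$. Therefore
$$\limsup_{R\to\infty}\int\varphi(\rho_1^R)\le\sup_{s\in[1-\eta,1]}\int\varphi(\gamma_s).$$
The right side tends to $\int\varphi(\gamma_1)$ as $\eta\to0$.

Since $\varphi'(\gamma_1)$ is bounded and continuous, $\int\varphi'(\gamma_1)(\rho_1^R-\gamma_1)\to0$. The identity
$$\varphi(z)-\varphi(w)-\varphi'(w)(z-w)=\frac{(z-w)^2}{(1+z)(1+w)^2}$$
and the boundedness of $\gamma_1$ now yield
$$\int\frac{(\rho^R_1-\gamma_1)^2}{1+\rho^R_1}\to0 .$$
The Cauchy–Schwarz inequality gives convergence in $L^1_{\rm loc}$, and hence in $L^1$. ∎

### 6.3. Proof of Theorem A

Define $\mathbb T$ by (5.2). It is symmetric, $\mathcal I$-measurable and independent of $o$. We used Section 3 only for countably many fields, and its conclusions hold simultaneously for all starting cells. So, outside a single null set and for every $o$, Lemma 3.4 excludes explosion, Proposition 6.1 gives assertion (1) and positive definiteness, and Proposition 6.2 gives assertion (2). If $\mathcal I$ is trivial, then $\mathbb T=\mathbb E\,T(K_0)$. ∎
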